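\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Os}{O(\sigma^{+})}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\numberwithin{equation}{section}


\begin{document}

\title[Removable singularities at infinity]
{Removable singularities at infinity for Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a complete Einstein metric is $C^2$ conformally compact away from
a closed subset of a smooth, compact, $n$-dimensional conformal infinity.
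We prove that if this subset has finite Hausdorff measure of dimension
$n(n-2)/(n+2)$, then the metric has a smooth or polyhomogeneous
compactification across it. No hypothesis is made on the curvature or the
topology near the subset. For submanifolds and $3\le n\le 6$, the resulting
bound on the codimension is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected Riemannian manifold of dimension
$n+1\ge4$, and let $(\Omega,\gamma)$ be a smooth Riemannian $n$-manifold,
possibly noncompact. We say that $g$ is \emph{conformally compact of class
$C^2$ along $(\Omega,\gamma)$} if $M$ is the interior of a smooth manifold
with boundary $\overline M=M\cup\Omega$ and, for some smooth defining
function $\rho$, the metric $\overline g=\rho^2g$ extends to a $C^2$ metric
on $\overline M$ that induces $\gamma$ on $\Omega$. The manifold
$\overline M$ need not be compact, and its ends are unrestricted.

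When $g$ is Einstein and $\Omega$ is compact, Chru\'sciel, Delay, Lee and
Skinner \cite{CDLS} proved that $g$ has a full Fefferman--Graham expansion,
following work of Anderson \cite{An2} in dimension four. Local results of
this kind are due to Helliwell \cite{He} and to Biquard and Herzlich
\cite{BH}. Each of these theorems improves a compactification that is
already given near the boundary point in question. Here we ask whether the
Einstein equation also produces a compactification at points where none is
given.

To make the question precise, let $(Y,\gamma)$ be a smooth, closed,
connected Riemannian $n$-manifold, let $\Lambda\subset Y$ be closed, and
suppose that $g$ is conformally compact of class $C^2$ along
$\Omega=Y\setminus\Lambda$. We call $\Lambda$ \emph{removable for $g$} if
there is an open embedding $\Phi\colon Y\times(0,R)\to M$ with two
properties, where $s$ denotes the coordinate on $(0,R)$:
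\begin{enumerate}
\item[(i)] $s^2\Phi^*g$ extends to a $C^2$ metric on $Y\times[0,R)$ that
induces $\gamma$ on $Y$;
\item[(ii)] $\Phi$ extends continuously by the identity on $\Omega$, and
$(\rho\circ\Phi)/s\to1$ there.
\end{enumerate}
A priori the part of $M$ lying over $\Lambda$ could have unbounded
curvature, infinite topology, cusps, or further ends.

The simplest case is $\Omega=\R^n=S^n\setminus\{\mathrm{point}\}$, which
arises when a sequence of conformally compact metrics is blown up at the
boundary. Under additional hypotheses, rigidity theorems for this conformal
infinity were obtained by Lee and Wang \cite{LW} and by Chang and Ge
\cite{CG,CG2}, and for cylindrical conformal infinities by Chang, Yang and
Zhang \cite{CYZ}. For $\R^3$, an unconditional proof that $g$ is hyperbolic
was recently presented by Mazurowski, Wang, Yao and Zhou \cite{MWYZ}, who
report that Chang and Ge have obtained the same result; see also \cite{Lo}.
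That proof ends in the case of equality of the Bishop--Gromov theorem. This
is not available for general $(Y,\gamma)$, where there is no model for $g$
and the missing collar has to be constructed.

Some restriction on $\Lambda$ is necessary. Consider the Riemannian version
of the extremal hyperbolic black hole \cite{Bi},
\begin{equation}\label{eq:example}
g=\frac{dr^2}{f(r)}+f(r)\,d\tau^2+r^2g_{\Hy^{n-1}},\qquad
f(r)=r^2-1+\frac2n\Bigl(\frac{r_*}{r}\Bigr)^{n-2},
\end{equation}
where $r>r_*=\sqrt{(n-2)/n}$ and $\tau\in\R/2\pi\mathbb Z$. It satisfies
$\Ric(g)=-ng$, and it is complete because $f$ has a double zero at $r_*$.
It is smoothly conformally compact along $S^1\times\Hy^{n-1}$, which is
conformal to the complement of an equatorial $S^{n-2}$ in the round $S^n$.
A cusp lies over the missing sphere. Since $g$ is not hyperbolic,
Corollary~\ref{cor:positive} below shows that this sphere is not removable.

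Our main result is that sufficiently thin sets are always removable. We
write $\mathcal H^d$ for $d$-dimensional Hausdorff measure on $Y$.

\begin{bigtheorem}\label{thm:main}
Let $(Y,\gamma)$ be a smooth, closed, connected Riemannian manifold of
dimension $n\ge3$, and let $\Lambda\subset Y$ be a closed set with
\[
\mathcal H^{d_n}(\Lambda)<\infty,\qquad
d_n=\frac{n(n-2)}{n+2}=n-4+\frac8{n+2}.
\]
Let $(M,g)$ be complete, with $\Ric(g)=-ng$, and conformally compact of
class $C^2$ along $(Y\setminus\Lambda,\gamma)$. Then $\Lambda$ is removable
for $g$. Moreover, the embedding $\Phi\colon Y\times(0,R)\to M$ can be
chosen so that
\[
\Phi^*g=s^{-2}\bigl(ds^2+G(s)\bigr),\qquad G(0)=\gamma,
\]
where the metrics $G(s)$ have the following regularity on all of $Y$:
\begin{enumerate}
\item[(a)] if $n$ is odd, $G$ is smooth up to $s=0$;
\item[(b)] if $n$ is even, $G$ is a smooth function of $x\in Y$, $s$ and
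$s^n\log s$.
\end{enumerate}
\end{bigtheorem}

\noindent{\it Remark.} In particular, submanifolds of codimension at least
four are removable in every dimension. For $3\le n\le6$, submanifolds of
codimension three are removable as well, and \eqref{eq:example} shows that
this is optimal.

\medskip

For larger sets, up to codimension two, the same proof shows that
removability is decided by one scalar function. This is the
\emph{renormalized distance} from a point $p\in M$,
\begin{equation}\label{eq:def-u}
u_p(x)=\lim_{z\to x}\bigl(d_g(p,z)+\log\rho(z)\bigr),\qquad x\in\Omega .
\end{equation}

\begin{bigtheorem}\label{thm:criterion}
Let $2n/(n-2)\le m\le\infty$ and $1/m+1/m'=1$. In Theorem~\ref{thm:main},
replace the hypothesis on $\Lambda$ by
$\mathcal H^{n-2m'}(\Lambda)<\infty$. Then $\Lambda$ is removable for $g$
if and only if $e^{-(n-2)u_p/2}\in L^m(\Omega)$ for some $p\in M$. In
particular, a closed set of finite $\mathcal H^{n-2}$ measure is removable
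if and only if $u_p$ is bounded below.
\end{bigtheorem}

If the conformal infinity has positive Yamabe constant, the conclusion
controls all of $M$.

\begin{bigcorollary}\label{cor:positive}
Suppose that $\Ric(g)=-ng$ and that $\Lambda$ is removable for $g$, as it is
under the hypotheses of Theorem~\ref{thm:main}. If $[\gamma]$ has positive
Yamabe constant, then $M$ is the interior of a compact manifold with
boundary $Y$. If $(Y,\gamma)$ is the round sphere, then $(M,g)$ is
hyperbolic space.
\end{bigcorollary}

For example, $\mathbb{CP}^2$ is not a boundary. Therefore no complete
Einstein $5$-manifold is conformally compact along the complement of a
finite smooth graph in the Fubini--Study $\mathbb{CP}^2$.

The proof recovers the missing collar from the functions $u_p$, in four
steps. First we show that a multiple of $e^{-(n-2)u_p/2}$ is a subsolution
of the Yamabe equation on $\Omega$ whose volume is at most that of the
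round sphere. These two inequalities go back to Dutta and Javaheri
\cite{DJ} and Li, Qing and Shi \cite{LQS}, and were adapted to a noncompact
boundary in \cite{CG,MWYZ}; we include proofs that need only a $C^2$
compactification. Second, the volume bound allows the differential
inequality to be extended across $\Lambda$, by the classical cutoff
argument for removable singularities \cite{HP,AH}. Third, we show that
whenever one of these subsolutions is large somewhere, it is polynomially
close to a standard bubble. Sending $p$ to the center and scale of that
bubble defines an almost isometry from an open subset of $M$ onto
$Y\times(0,R)$. Locating points by means of measures at infinity is an idea
familiar from \cite{BCG}. Finally, the harmonic map gauge of \cite{CDLS}
improves the resulting H\"older compactification to one of class $C^2$.

We do not know whether the exponent $d_n$ is optimal for general closed
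sets. In particular, unconditional removability of submanifolds of
codimension three remains open for $n\ge7$.

\section{The renormalized distance}\label{sec:distance}

From now on, $(M,g)$ is complete, satisfies $\Ric(g)=-ng$, and is
conformally compact of class $C^2$ along $\Omega=Y\setminus\Lambda$. Fix a
base point $o\in M$. Let $\omega$ be the volume of the unit $n$-sphere, and
put
\[
a=\frac{n-2}2,\qquad N=\frac{2n}{n-2},\qquad
c_n=\frac{n(n-2)}4,\qquad S=c_n\omega^{2/n}.
\]
Thus $S$ is the sharp constant in the inequality
$S\|w\|_N^2\le\|\nabla w\|_2^2$ on $\R^n$. The conformal Laplacian of
$\gamma$ is $L=-\Delta+\frac{n-2}{4(n-1)}R_\gamma$. Unmarked integrals and
norms are taken over $(Y,\gamma)$.

Let $t$ be any smooth local defining function, and let $\hat P$ be the
Schouten tensor of $\hat g=t^2g$. The Einstein equation reads
\begin{equation}\label{eq:einstein}
\hat\nabla^2t+t\hat P=\frac{|dt|^2_{\hat g}-1}{2t}\,\hat g .
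\end{equation}
In particular $|d\rho|_{\overline g}=1+O(\rho)$. Near any compact subset of
$\Omega$, we denote by $(x,s)$ the point with $\rho=s$ on the
$\overline g$-gradient line of $\rho$ issuing from $x$. In these
coordinates $\overline g$ has no mixed terms, and
\begin{equation}\label{eq:local-form}
\overline g=d\rho^2+\gamma+O(\rho).
\end{equation}

\begin{lemma}\label{lem:geodesic}
Let $K\subset\Omega$ be compact and let $\mathcal N$ be a neighborhood of
$K$ in $\overline M$. There are $s_0,C>0$ with the following property. Let
$c\colon[0,\ell]\to M$ be a unit-speed geodesic from a point outside
$\mathcal N$ to $(x,s')$, where $x\in K$ and $s'<s\le s_0$. Then
$|(\log\rho\circ c)'(\ell)+1|\le Cs'$, and for some $\tau\in[0,\ell]$,
\[
d_g\bigl(c(\tau),(x,s)\bigr)\le Cs^{1/2},\qquad
\bigl|\ell-\tau-\log(s/s')\bigr|\le Cs .
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal N$ is compact and covered by the coordinates
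above. Put $b=-(\log\rho\circ c)'$. In $\mathcal N$ the $g$-Hessian of
$-\log\rho$ is $g-(d\log\rho)^2+O(\rho)$, so
\[
b'=1-b^2+O(\rho),\qquad |b|\le1+O(\rho).
\]
Choose $s_0$ so that these errors are at most $1/4$ when $\rho\le3s_0$.

Follow $c$ backward from its endpoint. While $b>1/2$, the function $\rho$
grows exponentially. If $b\le1/2$ occurs before $\rho$ reaches $s_0$, then
within two more units of time $b\le-1/2$. This inequality persists, so
$\rho$ decays exponentially from then on. The $\overline g$-length
$\int\rho$ of the whole curve is then at most $Cs_0$. For small $s_0$ the
curve never leaves $\mathcal N$, a contradiction. The same length bound
shows that the curve cannot end before $\rho$ reaches $s_0$.

Thus $c$ has a final segment on which $b\ge1/2$ and $\rho$ decreases from
$s_0$ to $s'$. On this segment
\[
\Bigl(\frac{1-b}\rho\Bigr)'=-\frac{1-b}\rho+O(1),
\]
so $|1-b|\le C\rho$. Let $\tau$ be the time on the segment at which
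$\rho=s$. Integrating $1-b$ gives the estimate for $\ell-\tau$. The
$\gamma$-speed of the projection of $c$ to $\Omega$ is $O(\rho^{3/2})$, so
the projection moves by $O(s^{3/2})$ after time $\tau$. This gives the
remaining estimate.
\end{proof}

Applying the lemma to minimizing geodesics from a point
$p\notin\mathcal N$, we see that $d_g(p,(x,s))+\log s$ converges uniformly
on $K$ as $s\to0$. Hence the limit \eqref{eq:def-u} exists and is
continuous on $\Omega$. It satisfies
\begin{equation}\label{eq:lipschitz}
|u_p-u_q|\le d_g(p,q).
\end{equation}
If $c$ is a ray from $p$ converging to $x\in\Omega$, then
$u_{c(\tau)}(x)=u_p(x)-\tau$. We set
\[
v_p=(2e^{-u_p})^a .
\]

\begin{lemma}\label{lem:off-diagonal}
Let $K\subset\Omega$ be compact.
\begin{enumerate}
\item[(a)] For each neighborhood $\mathcal N$ of $K$ in $\overline M$,
there is $C$ such that $v_p\le C$ on $K$ for all $p\notin\mathcal N$.
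\item[(b)] For each $r>0$, there is $C$ such that
$v_p(x)v_p(y)\le Cv_o(x)$ for all $p\in M$, $x\in\Omega$ and $y\in K$ with
$d_\gamma(x,y)\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:geodesic} gives $u_p\ge\log s_0-C$ on $K$, which is (a).

For (b), after dividing $K$ into finitely many pieces we may assume that it
has a compact neighborhood $\mathcal N$ such that $\mathcal N\cap\Omega$
has diameter less than $r$. Points $x'\in M$ sufficiently near $x$ then lie
outside $\mathcal N$. By Lemma~\ref{lem:geodesic}, a minimizing geodesic
from $x'$ to $y'=(y,s')$ passes within a fixed distance of $o$. Therefore
\[
d_g(p,x')+d_g(p,y')\ge d_g(x',y')\ge d_g(o,x')+d_g(o,y')-C .
\]
In the limit, $u_p(x)+u_p(y)\ge u_o(x)+u_o(y)-C$. This proves (b), since
$u_o$ is bounded on $K$.
\end{proof}

\begin{lemma}\label{lem:subsolution}
For every $p\in M$,
\begin{equation}\label{eq:subsolution}
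Lv_p\le c_nv_p^{N-1}
\end{equation}
on $\Omega$ in the sense of distributions.
\end{lemma}

\begin{proof}
We first compute the $g$-mean curvature $H$ of the level sets of a smooth
defining function $t$, with respect to the normal pointing toward infinity.
Write $\tr_T$ for the $\hat g$-trace over a level set. By
\eqref{eq:einstein},
\[
H=n|dt|-\frac{t\,\tr_T\hat\nabla^2t}{|dt|}
=\frac n2\Bigl(|dt|+\frac1{|dt|}\Bigr)+\frac{t^2\tr_T\hat P}{|dt|}.
\]
Write $|dt|=1+kt+o(t)$. Then \eqref{eq:einstein} shows that the boundary is
umbilic, with principal curvatures $\pm k$. By the Gauss equation its
scalar curvature is $\hat R=2(n-1)\tr_T\hat P+n(n-1)k^2$. Thus
\begin{equation}\label{eq:mean-curvature}
H=n+\frac{\hat R}{2(n-1)}\,t^2+o(t^2).
\end{equation}

Now let $\phi$ be smooth near $x\in\Omega$, with $\phi\ge v_p$ and equality
only at $x$. Extend $\phi$ smoothly into $\overline M$, and take
$t=\rho\phi^{1/a}$. The function $d_g(p,\cdot)+\log t$ has boundary value
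$\log2+a^{-1}\log(\phi/v_p)$, which has a strict minimum at $x$. For small
$\epsilon$, the restriction of $d_g(p,\cdot)$ to $\{t=\epsilon\}$ therefore
has a local minimum at a point $z_\epsilon\to x$, with value
$r_\epsilon=\log(2/\epsilon)+o(1)$.

A minimizing geodesic from $p$ to $z_\epsilon$ meets the level set
orthogonally. By Lemma~\ref{lem:geodesic} it arrives pointing toward
infinity. The second variation formula and $\Ric(g)=-ng$ give
\[
H(z_\epsilon)\le n\coth r_\epsilon=n+\tfrac n2\epsilon^2+o(\epsilon^2).
\]
By \eqref{eq:mean-curvature}, the scalar curvature of $\phi^{2/a}\gamma$ at
$x$ is at most $n(n-1)$. This says that $L\phi\le c_n\phi^{N-1}$ at $x$.
Hence \eqref{eq:subsolution} holds in the viscosity sense. For an
inequality $-\Delta v\le f$ with $v$ and $f$ continuous, the viscosity and
distributional senses agree \cite{Is}.
\end{proof}

Let $V(r)=\omega\int_0^r\sinh^n\tau\,d\tau$. By the Bishop--Gromov theorem,
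$\Vol B(p,r)/V(r)$ decreases to a limit $\theta(p)\le1$ as $r\to\infty$.

\begin{lemma}\label{lem:volume}
For every $p\in M$,
\begin{equation}\label{eq:volume}
\int_\Omega v_p^N\le\omega\,\theta(p)\le\omega .
\end{equation}
Moreover, for every compact $K\subset\Omega$ there is a compact set of unit
vectors at $p$, of measure at least $\int_Kv_p^N$, each of which generates
a ray converging to a point of $K$.
\end{lemma}

\begin{proof}
Fix a small $s>0$. By \eqref{eq:local-form} and the uniform convergence in
\eqref{eq:def-u}, as $r\to\infty$,
\[
\Vol\bigl(B(p,r)\cap(K\times(0,s))\bigr)
=\frac{e^{nr}}n\Bigl(\int_Ke^{-nu_p}+o(1)\Bigr)
=\frac{V(r)}\omega\Bigl(\int_Kv_p^N+o(1)\Bigr).
\]
This proves \eqref{eq:volume}.

Let $\Theta$ be the set of limits of initial vectors of minimizing
geodesics from $p$ to points $(x_j,s_j)$ with $x_j\in K$ and $s_j\to0$. It
is compact, and by Lemma~\ref{lem:geodesic} its elements generate rays
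converging to points of $K$. Let $O$ be a neighborhood of $\Theta$ in the
unit sphere. If $s$ is small, every minimizing geodesic from $p$ to
$K\times(0,s)$ has its initial vector in $O$. Bishop's bound for the volume
element then shows that the volume displayed above is at most
$|O|V(r)/\omega$. Hence $\int_Kv_p^N\le|\Theta|$.
\end{proof}

\section{Extension across the singular set}

In this section and the next two, we assume that for some $m\in[N,\infty]$,
\begin{equation}\label{eq:hypothesis}
\mathcal H^{n-2m'}(\Lambda)<\infty,\qquad v_o\in L^m(\Omega).
\end{equation}
Then $\Lambda$ has measure zero, and $v_p\in L^m(Y)$ for every $p$ by
\eqref{eq:lipschitz}. Since $n-2N'=d_n$, the bound \eqref{eq:volume} shows
that \eqref{eq:hypothesis} holds with $m=N$ under the hypotheses of
Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:extension}
Each $v_p$ belongs to $H^1(Y)\cap L^\infty(Y)$ and satisfies
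\eqref{eq:subsolution} weakly on all of $Y$.
\end{lemma}

\begin{proof}
Write $v=v_p$, and suppose first that $m<\infty$. Then $1<m'<n/2$, and a
compact set of finite $\mathcal H^{n-2m'}$ measure has zero
$(2,m')$-capacity. Consequently there are smooth functions
$0\le\eta_j\le1$, equal to $1$ near $\Lambda$, with $\eta_j\to0$ in
$W^{2,m'}(Y)$ \cite[Sections 3.3 and 5.1]{AH}. For smooth $\phi\ge0$,
Lemma~\ref{lem:subsolution} gives
\[
\int v\,L\bigl((1-\eta_j)\phi\bigr)\le c_n\int v^{N-1}\phi .
\]
The left side converges to $\int vL\phi$, because $v\in L^m$. So
\eqref{eq:subsolution} holds on $Y$ in the sense of distributions.

If $m=\infty$, then $\Delta v\ge-C$ on $\Omega$. Locally $v$ differs by a
smooth function from a bounded subharmonic function, and such functions
extend across the polar set $\Lambda$. This gives the same conclusion.

We now have $-\Delta v\le f$ on $Y$, where $f=c_nv^{N-1}+Cv\in L^{N'}$. The
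nonnegative smooth functions $v_\epsilon=e^{\epsilon\Delta}v$ satisfy
$-\Delta v_\epsilon\le e^{\epsilon\Delta}f$, and hence
$\int|\nabla v_\epsilon|^2\le\|f\|_{N'}\|v\|_N$. Thus $v\in H^1(Y)$.

Finally, $v$ is a nonnegative $H^1$ solution of
$-\Delta v\le(c_nv^{N-2}+C)v$, and the potential is in $L^{n/2}$. Testing
with truncated powers of $v$, as in \cite{Tr}, gives $v\in L^k$ for all
$k<\infty$. The local maximum estimate \cite[Theorem 8.17]{GT} then shows
that $v$ is bounded.
\end{proof}

Testing \eqref{eq:subsolution} with $\eta^2v_p$, for a Lipschitz function
$\eta$ on $Y$, we obtain
\begin{equation}\label{eq:energy}
\int|\nabla(\eta v_p)|^2\le\int|\nabla\eta|^2v_p^2
+c_n\int\eta^2v_p^N+C\int\eta^2v_p^2,
\end{equation}
where $C$ depends only on $\gamma$.

\section{Concentration}

By Lemma~\ref{lem:extension}, the formula
\[
\sigma(p)=\exp\bigl(\inf\nolimits_\Omega u_p\bigr)
\]
defines a positive function on $M$. Its logarithm is $1$-Lipschitz, and
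$\sup v_p=(2/\sigma(p))^a$. It will take the place of the missing defining
function. For $x\in Y$ and $s>0$, define the \emph{bubble}
\[
U_{x,s}(y)=\Bigl(\frac{2s}{s^2+d_\gamma(x,y)^2}\Bigr)^a .
\]
On $\R^n$, the same formula gives the functions $v_p$ of hyperbolic space.
They satisfy $\int_{\R^n} U_{x,s}^N=\omega$, and their multiples are the
extremals of the Sobolev inequality. We will use the stability theorem of
Bianchi and Egnell \cite{BE}: for $w\in H^1(\R^n)$,
\begin{equation}\label{eq:BE}
\inf_{\lambda,x,s}\|w-\lambda U_{x,s}\|_N^2
\le C(n)\bigl(\|\nabla w\|_2^2-S\|w\|_N^2\bigr).
\end{equation}
From now on, constants may depend on $g$, $\gamma$ and $\Lambda$, but not
on $p$.

\begin{theorem}\label{thm:bubble}
There are $\sigma_0,\beta,C>0$ such that, for each $p$ with
$\sigma(p)<\sigma_0$, there is a point $F(p)=(x,s)\in Y\times(0,\infty)$
with
\[
C^{-1}\sigma(p)\le s\le C\sigma(p),\qquad
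\|v_p-U_{x,s}\|_N\le C\sigma(p)^{\beta/2}.
\]
Moreover, $\theta(p)\ge1-C\sigma(p)^\beta$.
\end{theorem}

\begin{proof}
Write $v=v_p$ and $\sigma=\sigma(p)$. Choose $z\in\Omega$ with
$v(z)\ge\frac12\sup v$, and put $d=d_\gamma(z,\cdot)$. We have
$-\Delta v\le C\sigma^{-2}v$. The local maximum estimate on $B(z,\sigma)$
gives $v(z)^N\le C\sigma^{-n}\int_{B(z,\sigma)}v^N$. Together with
\eqref{eq:volume}, this yields a constant $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:mass}
\int_{B(z,\sigma)}v^N\ge\kappa\omega,\qquad
\int_{Y\setminus B(z,\sigma)}v^N\le(1-\kappa)\omega .
\end{equation}

We use the second inequality to show that $v$ decays away from $z$. If
$\eta$ vanishes on $B(z,\sigma)$, H\"older's inequality gives
\[
c_n\int\eta^2v^N\le(1-\kappa)^{2/n}S\,\|\eta v\|_N^2 .
\]
By Aubin's inequality \cite{Au}, for each $\epsilon>0$ we have
$(S-\epsilon)\|w\|_N^2\le\|\nabla w\|_2^2+C_\epsilon\|w\|_2^2$ on $Y$. Also
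$\|w\|_2^2\le\nu^{2/n}\|w\|_N^2$ if the support of $w$ has volume at most
$\nu$. We can therefore fix $\nu>0$ so small that the last two terms of
\eqref{eq:energy} can be absorbed on the left. Using also Hardy's
inequality $\int d^{-2}w^2\le C\|w\|_{H^1}^2$, we obtain
\begin{equation}\label{eq:coercive}
\|\eta v\|_N^2+\int d^{-2}\eta^2v^2\le C_1\int|\nabla\eta|^2v^2
\end{equation}
whenever $\eta$ vanishes on $B(z,\sigma)$ and its support has volume at
most $\nu$.

Fix a smooth function $0\le\chi_0\le1$, equal to $1$ near $\Lambda$, whose
support has volume at most $\nu/2$. Fix $r>0$ so that balls of radius $2r$
have volume at most $\nu/2$. Put
\[
\chi=\max\bigl(\chi_0,\min(1,2-d/r)\bigr).
\]
The set $\{\chi<1\}$ is disjoint from $B(z,r)$ and lies in a compact subset
of $\Omega$ that is independent of $p$. Since $v_o$ is bounded,
Lemma~\ref{lem:off-diagonal}(b) gives
\begin{equation}\label{eq:far}
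v\le C/v(z)\le C\sigma^a\qquad\text{on }\{\chi<1\}.
\end{equation}
Choose $0<\beta\le1/2$ with $4C_1\beta^2\le1$, and apply
\eqref{eq:coercive} to $\eta=\chi\psi$, where
\[
\psi=\min\bigl((d/\sigma-1)_+,\,(d/\sigma)^\beta\bigr).
\]
On $\{d\ge4\sigma\}$ we have $|\nabla\psi|=\beta\psi/d$, and elsewhere
$|\nabla\psi|\le1/\sigma$. Hence
\[
\int|\nabla\eta|^2v^2\le2\beta^2\int d^{-2}\eta^2v^2
+\frac2{\sigma^2}\int_{B(z,4\sigma)}v^2+C\sigma^{2a-2\beta}.
\]
The first term is absorbed in \eqref{eq:coercive}. The other two are
bounded, because $v\le(2/\sigma)^a$ and $a\ge1/2$. Thus
$\|\eta v\|_N\le C$. Combining this with \eqref{eq:far}, we find
\begin{equation}\label{eq:tail}
\|v\|_{L^N(\{d\ge\sqrt\sigma\})}\le C\sigma^{\beta/2}.
\end{equation}

Now let $0\le\zeta\le1$ equal $1$ on $B(z,\sqrt\sigma)$ and $0$ outside
$B(z,2\sqrt\sigma)$, with $|\nabla\zeta|\le\sigma^{-1/2}$, and put
$w=\zeta v$. By \eqref{eq:energy}, \eqref{eq:tail} and H\"older's
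inequality,
\[
\|\nabla w\|_2^2\le c_n\Bigl(\int v^N\Bigr)^{2/n}\|w\|_N^2+C\sigma^\beta
\le S\|w\|_N^2+C\sigma^\beta .
\]
Regard $w$ as a function on $\R^n$ by means of normal coordinates at $z$.
This changes its norms by factors $1+O(\sigma)$. Since
$\int w^N\ge\kappa\omega$, the first inequality and the Euclidean Sobolev
inequality imply $\int v^N\ge\omega-C\sigma^\beta$. With
\eqref{eq:volume}, this proves the bound on $\theta(p)$.

The second inequality and \eqref{eq:BE} give a Euclidean bubble with
$\|w-\lambda U_{x,s}\|_N\le C\sigma^{\beta/2}$. Comparing norms and using
$w\ge0$, we get $\lambda=1+O(\sigma^{\beta/2})$. By \eqref{eq:mass}, the
bubble has a definite part of its mass in $B(z,\sigma)$, so
$s+|x-z|\le C\sigma$. It has half of its mass in $B(x,s)$, where
$w\le(2/\sigma)^a$, so $s\ge\sigma/C$.

Finally, on $B(z,2\sqrt\sigma)$ the Euclidean bubble and the bubble of $Y$
differ by a factor $1+O(\sigma)$. Outside that ball both have $L^N$ norm
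$O(\sigma^{a/2})$. Together with \eqref{eq:tail}, this completes the proof.
\end{proof}

By \eqref{eq:lipschitz}, the value $F(p)$ also serves for every point of
$B(p,\sigma(p))$, after increasing $C$. We may therefore take $F$ to be
measurable.

\section{Construction of a collar}

Give $Y\times(0,\infty)$ the metric $h=s^{-2}(ds^2+\gamma)$. We will show
that a smoothing of $F$ is a diffeomorphism onto a collar, and that it is
asymptotically an isometry. We always assume that $\sigma(p)$ is
sufficiently small. We write $\Os$ for a quantity bounded by
$C\sigma(p)^\alpha$, for some positive constants $C$ and $\alpha$
independent of $p$.

If $F(p)=(x_p,s_p)$, we use near $F(p)$ the chart
$(y,t)\mapsto(\exp_{x_p}(s_py),s_pt)$, which we call the \emph{rescaled
chart}. On any fixed compact subset of the upper half-space $\Hy^{n+1}$,
the metric $h$ in this chart differs from the hyperbolic metric by $\Os$ in
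every $C^k$ norm.

\begin{lemma}\label{lem:curvature}
There is $r_0\in(0,1/4)$ such that the injectivity radius at $p$ exceeds
$4r_0$. In normal coordinates on $B(p,4r_0)$, the metric $g$ differs from
the hyperbolic metric by $\Os$ in every $C^k$ norm.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:bubble} there is a positive $\epsilon=\Os$ such that
\[
\Vol B(q,r)\ge(1-\epsilon)V(r)\qquad\text{for all }q\in B(p,4),\ r>0 .
\]
A theorem of Anderson \cite[Theorem 3.2]{An} bounds the harmonic radius
from below when the Ricci curvature is bounded and all balls below a fixed
radius have sufficiently nearly Euclidean volume. Elliptic regularity for
the Einstein equation then gives uniform bounds on $B(p,3)$ for all
derivatives of the curvature, and a uniform lower bound for the injectivity
radius.

Let $W$ be the Weyl tensor of $g$. For an Einstein metric, Gray's expansion
\cite{Gr} becomes
\[
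\frac{\Vol B(q,r)}{V(r)}=1-\frac{|W(q)|^2}{120(n+3)(n+5)}\,r^4+O(r^6),
\]
and the remainder is uniform by the preceding bounds. Taking
$r=\epsilon^{1/6}$ gives $|W|^2\le C\epsilon^{1/3}$ on $B(p,2)$. By
interpolation, $\nabla^kW=\Os$ on $B(p,1)$ for each $k$. The Jacobi
equation now gives the assertion about normal coordinates.
\end{proof}

\begin{lemma}\label{lem:isometry}
For $q,q'\in B(p,2r_0)$,
\[
d_h\bigl(F(q),F(q')\bigr)=d_g(q,q')+\Os .
\]
\end{lemma}

\begin{proof}
The ratios of $v_p$, $v_q$ and $v_{q'}$ are bounded, by
\eqref{eq:lipschitz}. On the other hand, two bubbles of small scale whose
parameters are far apart for $h$ have nearly all their mass on disjoint
sets. So Theorem~\ref{thm:bubble} implies that $F(q)$ and $F(q')$ lie
within a bounded distance of $F(p)$. Let $\xi,\xi'\in\Hy^{n+1}$ represent
them in the rescaled chart.

For $\xi=(x,s)$, put
\[
b_\xi(y)=\log\frac{s^2+|x-y|^2}s,\qquad y\in\R^n .
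\]
The difference $b_\xi-b_{\xi'}$ is the Busemann cocycle of $\Hy^{n+1}$. It
extends to $S^n=\R^n\cup\{\infty\}$ with a uniformly bounded Lipschitz
constant, and its maximum is $d_{\Hy}(\xi,\xi')$.

Let $\delta=\sigma(p)^{\beta/4}$. Let $E$ be the set of points of
$\Omega\cap B(x_p,\sqrt{\sigma(p)})$ at which
\[
|v_q/U_{F(q)}-1|\le\delta\quad\text{and}\quad
|v_{q'}/U_{F(q')}-1|\le\delta .
\]
By Theorem~\ref{thm:bubble} and Chebyshev's inequality, $Y\setminus E$ has
measure $\Os$ with respect to the comparable measures $U_{F(q)}^NdV$ and
$U_{F(q')}^NdV$. We replace $E$ by a compact subset with the same property.
Then
\begin{equation}\label{eq:E-mass}
\int_Ev_q^N=\omega+\Os .
\end{equation}
Regarded as a subset of $S^n$ through the rescaled chart, $E$ has a
complement of measure $\Os$, so it is $\Os$-dense. On $E$ we have
$u_q-u_{q'}=b_\xi-b_{\xi'}+\Os$. Consequently
\[
\sup_E(u_q-u_{q'})=d_h\bigl(F(q),F(q')\bigr)+\Os .
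\]

By \eqref{eq:lipschitz}, this supremum is at most $\ell=d_g(q,q')$.
Conversely, by \eqref{eq:E-mass} and Lemma~\ref{lem:volume}, the initial
vectors of rays from $q$ to $E$ are $\Os$-dense in the unit sphere at $q$.
The curvature is bounded on $B(q,2)$ by Lemma~\ref{lem:curvature}. Hence
one of these rays $c$ satisfies $d_g(c(\ell),q')=\Os$. At its endpoint
$y\in E$,
\[
u_q(y)-u_{q'}(y)=u_q(y)-u_{c(\ell)}(y)+\Os=\ell+\Os .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:smoothing}
After decreasing $\sigma_0$, there is a smooth map
$\Psi\colon\{\sigma<\sigma_0\}\to Y\times(0,\infty)$ such that
$d_h(\Psi,F)=\Os$ and $\nabla^k(\Psi^*h-g)=\Os$ for each $k$. It is
injective on balls of radius $r_0$.
\end{lemma}

\begin{proof}
Embed $Y$ in a Euclidean space, and let $\Pi$ be the nearest point
retraction of a tubular neighborhood onto $Y$. Fix a nonzero smooth
function $\kappa_0\ge0$ with compact support in $(0,r_0)$, and define
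\[
Af(q)=\frac{\int_M\kappa_0(d_g(q,\cdot))\,f\,dV_g}
{\int_M\kappa_0(d_g(q,\cdot))\,dV_g}.
\]
Writing $F=(x,s)$, put $\Psi=\bigl(\Pi(Ax),(A(s^n))^{1/n}\bigr)$.

To estimate $\Psi$ near $p$, identify $B(p,2r_0)$ with a hyperbolic ball by
normal coordinates, and use the rescaled chart in the target. By
Lemmas~\ref{lem:curvature} and~\ref{lem:isometry}, $F$ preserves hyperbolic
distances up to $\Os$. It follows that $F=I+\Os$ for an isometry $I$ of
$\Hy^{n+1}$. Indeed, in the hyperboloid model fix $n+2$ linearly
independent points of the ball. Their Gram matrix is preserved up to $\Os$,
so some isometry agrees with $F$ on them up to $\Os$. Every other point is
determined linearly by its inner products with these.

On the half-space with coordinates $(y,t)$, the functions $y^i$ and $t^n$
are harmonic. Hence $y^i\circ I$ and $t^n\circ I$ are reproduced exactly by
the hyperbolic version of $A$. By Lemma~\ref{lem:curvature}, the kernel of
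$A$ differs from the hyperbolic kernel by $\Os$ in every $C^k$ norm. After
rescaling by $s_p$, the embedding of $Y$ and the retraction $\Pi$ are
affine up to errors of the same kind. Since derivatives of $Af$ fall only
on the kernel, we conclude that $\Psi=I+\Os$ in $C^k(B(p,r_0))$ for every
$k$. All the assertions follow.
\end{proof}

\begin{theorem}\label{thm:collar}
Assume \eqref{eq:hypothesis}. There are $R,\alpha>0$ and an open embedding
$\Phi_0\colon Y\times(0,R)\to M$ such that
\begin{equation}\label{eq:holder}
|\nabla^k(\Phi_0^*g-h)|_h\le Cs^\alpha,\qquad 0\le k\le3 .
\end{equation}
It extends continuously by the identity on $\Omega$, and
$(\rho\circ\Phi_0)/s\to1$ there.
\end{theorem}

\begin{proof}
We first identify $\Psi$ near $\Omega$. Let $p=(x,s)$ in the coordinates of
Section~\ref{sec:distance}, with $x$ in a compact subset of $\Omega$ and
$s\to0$. By \eqref{eq:local-form},
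\[
u_p(y)\le d_g\bigl(p,(y,s')\bigr)+\log s'+O(s').
\]
The metric converges to the hyperbolic metric in coordinates rescaled by
$s$. Taking $s'$ to be a small multiple of $s$, we deduce that
$v_p\ge(1-o(1))U_{x,s}$ on $B(x,Ts)$ for every fixed $T$. Thus
$\sigma(p)\to0$. Since $\int v_p^N\le\omega$, it also follows that
$\|v_p-U_{x,s}\|_N\to0$. Comparison with Theorem~\ref{thm:bubble} gives
\begin{equation}\label{eq:identity}
d_h\bigl(\Psi(x,s),(x,s)\bigr)\to0
\qquad\text{as $s\to0$, locally uniformly in $x\in\Omega$.}
\end{equation}

The function $s\circ\Psi$ is comparable to $\sigma$. Choose $R$ so that
$\sigma\le\sigma_0/2$ on $\mathcal U=\Psi^{-1}(Y\times(0,R))$. This set is
nonempty by \eqref{eq:identity}. The metric $\Psi^*h$ is uniformly
equivalent to $g$, so a partial lift of a smooth path in $Y\times(0,R)$ has
finite $g$-length. By completeness it has an endpoint in
$\{\sigma\le\sigma_0/2\}$, and can be continued. Hence
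$\Psi\colon\mathcal U\to Y\times(0,R)$ is a covering map.

Suppose that $p_j\in\mathcal U$ and $\Psi(p_j)\to(x,0)$, with $x\in\Omega$.
By Theorem~\ref{thm:bubble}, the supremum of $v_{p_j}$ over any
neighborhood of $x$ tends to infinity. Lemma~\ref{lem:off-diagonal}(a) then
shows that $p_j\to x$ in $\overline M$, so \eqref{eq:identity} applies to
$p_j$. In particular, any two preimages of $(x,s)$ are at distance less
than $r_0$ when $s$ is small, and so they coincide by
Lemma~\ref{lem:smoothing}. The covering therefore has one sheet.

Let $\Phi_0$ be its inverse. The estimate \eqref{eq:holder} follows from
Lemma~\ref{lem:smoothing}. The behavior along $\Omega$ follows from the
preceding paragraph and \eqref{eq:identity}.
\end{proof}

\section{The asymptotic expansion}

It remains to improve the decay rate in \eqref{eq:holder}. This step is
known in substance (compare \cite{BH}). We deduce the form that we need
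from the linear theory in \cite{CDLS,Lee}. We write $C^{k,\lambda}_\delta$
for $s^\delta$ times the intrinsic H\"older space of $h$ on
$Y\times(0,R]$, with $0<\lambda<1$ fixed.

\begin{lemma}\label{lem:C2}
Let $g_0$ be a metric on $Y\times(0,R)$ with $\Ric(g_0)=-ng_0$, and suppose
that $|\nabla^k(g_0-h)|_h\le Cs^\alpha$ for $0\le k\le3$ and some
$\alpha>0$. After decreasing $R$, there is a diffeomorphism $H$ of
$Y\times(0,R]$, with $d_h(H(z),z)\to0$ as $s(z)\to0$, such that
$s^2H_*g_0$ extends to a $C^2$ metric that induces $\gamma$ on $Y$.
\end{lemma}

\begin{proof}
We may assume that $\alpha<1$. Replace $h$ by
$s^{-2}(ds^2+\gamma-s^2P_\gamma)$, where $P_\gamma$ is the Schouten tensor
of $\gamma$. The hypothesis is unchanged, and now
$\Ric(h)+nh\in C^{0,\lambda}_3$ \cite{FG}. For small $R$ we have the
following two facts.
\begin{enumerate}
\item[(i)] On vector fields vanishing at $s=R$, the operator
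$\nabla^*\nabla-\Ric(h)$ is an isomorphism from $C^{k+2,\lambda}_\delta$ to
$C^{k,\lambda}_\delta$ for $-1<\delta<n+1$
\cite[proof of Lemma 4.3]{CDLS}.
\item[(ii)] Let $\Delta_L$ be the Lichnerowicz Laplacian of $h$, and let
$0<\delta<\delta'<n$. If $w\in C^{2,\lambda}_\delta$ and
$(\Delta_L+2n)w\in C^{0,\lambda}_{\delta'}$, then
$w\in C^{2,\lambda}_{\delta'}$ near $s=0$
(\cite[Lemma 6.4(b)]{Lee}; see \cite[Section 5]{CDLS}).
\end{enumerate}

Fix $0<\delta<\alpha$. For a small vector field $X$ vanishing at $s=R$, put
$H_X(z)=\exp_z X(z)$. Consider the tension field of $H_X$ as a map from
$h+w$ to $h$, pulled back by $dH_X$. In rescaled charts it is a smooth
function, with uniform bounds, of the $2$-jet of $X$ and the $1$-jet of
$w$, and it vanishes when $X=0$ and $w=0$. It therefore defines a $C^1$ map
from a neighborhood of zero in
$C^{3,\lambda}_\delta\times C^{2,\lambda}_\delta$ to
$C^{1,\lambda}_\delta$. Up to sign, its derivative in $X$ at zero is the
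operator in (i).

Cut off $g_0-h$ between $s=\epsilon$ and $s=2\epsilon$. The resulting
tensor tends to zero in $C^{2,\lambda}_\delta$ as $\epsilon\to0$. The
implicit function theorem gives a small $X\in C^{3,\lambda}_\delta$ such
that $H=H_X$ is a diffeomorphism that is harmonic from $g_0$ to $h$ near
$s=0$. It is smooth by elliptic regularity.

The tensor $w=H_*g_0-h$ lies in $C^{2,\lambda}_\delta$. Near $s=0$ the
identity is harmonic from $h+w$ to $h$, so the Einstein equation takes the
form
\[
\tfrac12(\Delta_L+2n)w=-\bigl(\Ric(h)+nh\bigr)+Q(w).
\]
Here $Q$ vanishes to second order in the $2$-jet of $w$, so
$Q(w)\in C^{0,\lambda}_{2\delta}$. By (ii), the weight $\delta$ can be
replaced by $\min(2\delta,5/2)$. After finitely many steps,
$w\in C^{2,\lambda}_{5/2}$. In fixed coordinates on $Y\times[0,R)$, the
components of $s^2w$ and their first two derivatives are then $O(s^{1/2})$.
Since $s^2h$ is smooth, this proves the lemma.
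\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $e^{-au_p}\in L^m(\Omega)$ for some $p$, then \eqref{eq:hypothesis}
holds. Let $\Phi_0$ be given by Theorem~\ref{thm:collar}, and apply
Lemma~\ref{lem:C2} to $\Phi_0^*g$. The embedding $\Phi=\Phi_0\circ H^{-1}$
has properties (i) and (ii) of the introduction, so $\Lambda$ is removable.

Conversely, suppose that $\Lambda$ is removable. The metric $\Phi^*g$ is
complete toward $s=0$, so $\Phi(Y\times(0,R/2])$ is closed in $M$. We may
therefore use $\Phi$ to attach all of $Y$ to $M$ as a boundary. By
Section~\ref{sec:distance}, the renormalized distance for this
compactification is continuous on $Y$. It agrees with $u_p$ on $\Omega$ by
property (ii), so $u_p$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=N$ in Theorem~\ref{thm:criterion}. Then $n-2m'=d_n$, and the
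integrability condition holds by \eqref{eq:volume}. Thus $\Lambda$ is
removable. The metric $\Phi^*g$ is now an Einstein metric on a collar of
the closed manifold $Y$, conformally compact of class $C^2$, with smooth
boundary metric $\gamma$. The main theorem of \cite{CDLS} states that a
$C^{1,\lambda}$ diffeomorphism fixing $Y$ puts any such metric in the form
$s^{-2}(ds^2+G(s))$, with $G(0)=\gamma$ and with the regularity asserted in
(a) and (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:positive}]
Attach $Y$ to $M$ as above, so that Lemma~\ref{lem:extension} applies with
empty singular set. Let
$\mathcal Y=\inf_{w\ne0}\|w\|_N^{-2}\int wLw$, which is positive by
hypothesis. Testing \eqref{eq:subsolution} with $v_p$ and using
\eqref{eq:volume}, we obtain the inequality of \cite{DJ,LQS},
\[
(\mathcal Y/c_n)^{n/2}\le\int v_p^N\le\omega\,\theta(p)
\qquad\text{for all }p\in M .
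\]
In particular $\inf u_p$ is bounded above, uniformly in $p$. For $p$
outside $\Phi(Y\times(0,R/2))$, we have
$u_p\ge d_g\bigl(p,\Phi(Y\times\{R/2\})\bigr)-C$. The complement of this
collar is therefore bounded, and hence compact. So $M\cup Y$ is compact.

For the round sphere, $\mathcal Y=S$ and so $\theta(p)=1$. The case of
equality in the Bishop--Gromov theorem shows that $(M,g)$ is hyperbolic
space.
\end{proof}

\end{document}
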